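\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Sharp bounds on the number of resonances for Maxwell's equations with impedance boundary conditions and for the Robin Laplacian}
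\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Resonances are counted for a smooth obstacle of arbitrary shape in $\R^3$. Two problems are treated: Maxwell's equations with an impedance boundary condition, and the Helmholtz equation with a Robin boundary condition. For every obstacle, the number of resonances of modulus at most $r$ is shown to be of exact order $r^3$, unless the boundary parameter lies in a real set of Hausdorff dimension zero. In particular, this holds for almost every absorbing impedance and almost every self-adjoint Robin condition. The resonances are found in a sector around the negative imaginary axis, and their mean density is bounded below by an explicit multiple of the volume of the obstacle.
\end{abstract}

\tableofcontents

\section*{Symbols and Notation}
\begin{tabular}{ll}
$\cO$, $\Omega$, $\Gamma$, $\nu$ & obstacle, exterior domain, boundary, normal pointing into $\Omega$\\
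$k$, $t$, $\cT$ & wavenumber, boundary parameter, admissible parameters\\
$G(k)$, $S_k$ & free resolvent, single layer operator\\
$U(k)$, $B(k)$ & layer potential and boundary operator, Section~\ref{sec:reduction}\\
$D_\Lambda(k)$ & determinant on the disc $|k|\le\Lambda$, Proposition~\ref{prop:det}\\
$N(r)$, $N_\Sigma(r)$ & counting functions, Definition~\ref{def:res}
\end{tabular}

\section{Introduction}

Resonances are the poles of the solution operator of an exterior problem after its continuation to complex wavenumbers. They describe how waves oscillate and decay near an obstacle, much as eigenvalues describe waves in a cavity. For a cavity in $\R^3$, Weyl's law gives of order $r^3$ eigenfrequencies below $r$. For an acoustic obstacle, the number $N(r)$ of resonances of modulus at most $r$ is $O(r^3)$ by \cite{Mel84}. Whether a general obstacle attains this order is a long-standing open problem. The best lower bound known for all shapes is $N(r)\ge cr^2$. It comes from the purely imaginary resonances of \cite{LP69,Bea74}; see the discussion in \cite[Sec.~1]{Chr17}.

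The question is best understood in even dimension $d$, where the order $r^d$ is attained by every smooth obstacle \cite{Chr17}. There the leading singularity of the wave trace, which measures the volume of the obstacle, is spread over all times and forces resonances \cite{SZ94}. In odd dimensions this singularity is supported at time zero, and the argument gives no information. The order $r^3$ is known for the ball \cite{Ste06} and for obstacles that trap sufficiently many quasimodes \cite{Ste99}.

In this paper, $\cO\subset\R^3$ is an arbitrary smooth obstacle with boundary $\Gamma$ and exterior $\Omega$. We study the Maxwell problem
\begin{equation}\label{eq:M}
\curl E=\ii kH,\quad \curl H=-\ii kE\quad\text{in }\Omega,\qquad
\nu\times H-t\sigma E_T=\psi\quad\text{on }\Gamma,
\end{equation}
and the Robin problem
\begin{equation}\label{eq:R}
\Delta u+k^2u=0\quad\text{in }\Omega,\qquad \partial_\nu u+t\sigma u=\psi\quad\text{on }\Gamma .
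\end{equation}
Here $\sigma$ is a fixed positive function and $t$ is a constant. For $t>0$, (\ref{eq:M}) is the absorbing Leontovich condition. For real $t$, (\ref{eq:R}) is self-adjoint. We show that
\begin{equation}\label{eq:intro}
cr^3\le N(r)\le Cr^3\qquad\text{for all large }r
\end{equation}
for every admissible $t$ outside a subset of $\R$ of Hausdorff dimension zero (Theorem~\ref{thm:main}). No convexity, symmetry or dynamical hypothesis is made. The lower bound holds already for the resonances with $\Im k<-|k|/2$. In a logarithmic mean, their number is at least $p|\cO|r^3/(3\pi^2)$, where $p=2$ for (\ref{eq:M}) and $p=1$ for (\ref{eq:R}).

The theorem does not say which real parameters are exceptional. It therefore does not settle the Dirichlet, Neumann or perfectly conducting problems, nor the problem for a real $t$ prescribed in advance.

The proof brings the volume of the obstacle back into play. A single layer ansatz leads to a boundary operator $B(k)$ that is singular at the resonances and also at the eigenfrequencies of the interior cavity. The latter obey Weyl's law. If there were few resonances, these real zeros would force a determinant of $B(k)$ to be as small as $e^{-c|k|^3}$ on the negative imaginary axis. We exclude this by a polynomial bound for $B(k)^{-1}$ on that axis (Theorems~\ref{thm:stab} and~\ref{thm:real}), although the kernel of $B(k)$ grows exponentially there. Two further difficulties arise. The operator $B(k)$ is not a trace class perturbation of a fixed operator, and in the Maxwell case its natural form does not even depend compactly on $k$. They are handled by a frequency splitting and by a rescaling of the surface charge.

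Closest to our result are the theorems on generic scatterers in odd dimensions. For generic potentials, see \cite{Chr05,CH05,DV14,Cun26}. For generic star-shaped obstacles, \cite{Chr06} shows that $\limsup\ln N(r)/\ln r$ equals the dimension. These works vary the scatterer in a family containing one member that is known to have many resonances. Here the obstacle is fixed, no such member is needed, and the bound holds for all large $r$. For strictly convex obstacles, resonances in thin regions are counted in \cite{SZ99,Jin15,Pet23}; these counts are of order $r^2$.

Several of our tools have earlier sources. Self-adjointness at imaginary wavenumbers was exploited in \cite{LP69,Bea74}. Holomorphic dependence on a parameter is the main tool of \cite{Chr05}. Our singular value estimates follow \cite{Zwo89,Vod92}. A Fourier cut-off at a large multiple of the wavenumber, with a Neumann series for the high frequencies and analyticity for the low ones, is the technique of \cite{MS11,MS22}. The rescaling of the charge is familiar from low-frequency electromagnetics \cite{ZC00}.

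The paper is organized as follows. Section~\ref{sec:setting} defines the resonances and reduces both problems to the boundary. Section~\ref{sec:stab} proves the stability estimate for non-real $t$. Section~\ref{sec:split} constructs and estimates the determinant. Section~\ref{sec:real} extends the stability estimate to almost all real $t$. Section~\ref{sec:count} counts the zeros of the determinant and contains the main result.

\section{Setting}\label{sec:setting}

\subsection{Geometric setting and layer potentials}

Let $\cO\subset\R^3$ be nonempty, open and bounded with $C^\infty$ boundary $\Gamma$, and let $\Omega=\R^3\setminus\overline\cO$ be connected. We fix a ball $B_R\supset\overline\cO$ centered at the origin. The unit normal $\nu$ points into $\Omega$. Traces from $\Omega$ and from $\cO$ carry the superscripts $+$ and $-$, and $E_T$ is the tangential component of $E$. We fix $\sigma\in L^\infty(\Gamma)$ with $\sigma\ge\sigma_0>0$.

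We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Gamma)$, and $\|\cdot\|_s$ for the norm of $H^s(\Gamma)$. Let $L^2_0$ consist of the functions with mean zero on each component of $\Gamma$. The space $L^2_T$ of tangential fields has the orthogonal decomposition
\begin{equation}\label{eq:hodge}
L^2_T=L^2_{T,0}\oplus\nabla_\Gamma H^1(\Gamma),\qquad L^2_{T,0}=\{j\in L^2_T:\dv_\Gamma j=0\}.
\end{equation}
The operator $\mathsf L=\nabla_\Gamma\Delta_\Gamma^{-1}$ on $L^2_0$ has order $-1$, and $\dv_\Gamma\mathsf L\rho=\rho$.

For $k\in\C$, let $G(k)$ be convolution with $e^{\ii k|x|}/(4\pi|x|)$. A density $q$ on $\Gamma$ is identified with the distribution $q\,dS$. Thus $G(k)q$ is the single layer potential, and we denote its trace by $S_kq$. We use the following standard facts; see \cite[Chaps.~3--5]{Ned01}. The jump relations read
\begin{equation}\label{eq:jump}
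\partial_\nu^\pm G(k)q=(\mp\tfrac12+K_k')q,\qquad
\nu\times(\curl G(k)j)^\pm=(\pm\tfrac12+M_k)j
\end{equation}
for scalar $q$ and tangential $j$. The operators $S_0$, $K_0'$, $M_0$ are pseudodifferential of order $-1$, and $S_0$ is elliptic and positive. Finally, Plancherel's theorem gives
\begin{equation}\label{eq:coercive}
(S_{\ii\lambda}q,q)\ge\lambda^{-2}\|q\,dS\|^2_{H^{-1}(\R^3)}\ge c\lambda^{-2}\|q\|_{-1/2}^2,\qquad\lambda\ge1 .
\end{equation}

\subsection{The exterior problems and their resonances}

We treat the two problems in parallel and set
\[
\begin{array}{llll}
\text{Maxwell case (\ref{eq:M}):}&\cT=\C\setminus(-\infty,0],&Y=L^2_T,&p=2,\\[2pt]
\text{Robin case (\ref{eq:R}):}&\cT=\C,&Y=L^2(\Gamma),&p=1.
\end{array}
\]
The parameter $t$ ranges over a compact subset $K$ of $\cT$. The constants in $\lesssim$ depend only on $\cO$, $\sigma$ and $K$, unless stated otherwise.

For $k=\ii\lambda$ with $\lambda>0$ large, each problem has at most one finite energy solution. Indeed, for $\psi=0$, Green's formula gives
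\[
\lambda\int_\Omega(|E|^2+|H|^2)=-t\int_\Gamma\sigma|E_T|^2,\qquad\text{respectively}\qquad
\int_\Omega(|\nabla u|^2+\lambda^2|u|^2)=t\int_\Gamma\sigma|u|^2 .
\]
The first identity forces $E=H=0$ for $t\in\cT$. The second forces $u=0$ for large $\lambda$, by the multiplicative trace inequality. Lemma~\ref{lem:zeros} below shows that the solution exists and that the solution operator
\[
\cR(k):Y\to L^2(\Omega\cap B_R),\qquad\psi\mapsto(E,H)\ \text{ or }\ \psi\mapsto u,
\]
continues meromorphically to $\C$.

For a meromorphic operator family $F$, let $\mult(F,k_0)$ be the dimension of the space of principal parts at $k_0$ of the functions $F(k)h(k)$, where $h$ runs through all vector-valued functions holomorphic near $k_0$. Composition with holomorphic families does not increase $\mult$. We use the following consequence of the Gohberg--Sigal theory; see \cite{GS71} or \cite[App.~C]{DZ19}. If $F=A(I+T)$, where $A$ is holomorphic and invertible, $T$ is holomorphic and of trace class, and $\det(I+T)\not\equiv0$, then
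\begin{equation}\label{eq:GS}
\mult(F^{-1},k_0)=\operatorname{ord}_{k_0}\det(I+T)\ge\dim\ker F(k_0).
\end{equation}

\begin{definition}\label{def:res}
A resonance is a pole $k_0\ne0$ of $\cR$, and its multiplicity is $\mult(\cR,k_0)$. We denote by $N(r)$ the number of resonances with $|k|\le r$, counted with multiplicity. We denote by $N_\Sigma(r)$ the number of those that lie in
\[
\Sigma=\{k\in\C:\Im k<-|k|/2\}.
\]
\end{definition}

\begin{remark}
The continued resolvent has the same nonzero poles and multiplicities. It is obtained from $\cR$ by subtracting a free solution, and $\cR$ is obtained from it by subtracting a lifting of the boundary data. Both operations are holomorphic in $k\neq0$.
\end{remark}

\subsection{Reduction to the boundary}\label{sec:reduction}

In the Robin case we set $X=L^2(\Gamma)$ and
\[
U(k)\varphi=u=G(k)\varphi,\qquad B(k)\varphi=(-\tfrac12+K_k'+t\sigma S_k)\varphi,\qquad B_0=-\tfrac12I .
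\]
In the Maxwell case we set $X=L^2_{T,0}\times L^2_0$. For $\varphi=(j_0,\rho)\in X$ we define
\begin{equation}\label{eq:ansatz}
j=j_0+\ii k\mathsf L\rho,\qquad E=\ii kG(k)j-\nabla G(k)\rho,\qquad H=\curl G(k)j ,
\end{equation}
and $U(k)\varphi=(E,H)$. Since $\dv_\Gamma j=\ii k\rho$, these fields solve Maxwell's equations in $\cO\cup\Omega$. The trace $E_T$ is the same from both sides, and $\nu\times H^+-\nu\times H^-=j$. We set
\begin{align*}
B(k)\varphi&=(\tfrac12+M_k)j-t\sigma\bigl(\ii k(S_kj)_T-\nabla_\Gamma S_k\rho\bigr),\\
B_0\varphi&=\tfrac12j_0+t\sigma\nabla_\Gamma S_0\rho .
\end{align*}
In both cases, $U(k)\varphi$ solves the exterior problem with data $\psi=B(k)\varphi$. We write $B(k;t)$ when the dependence on $t$ matters, and $X^s$ for the completion of $X$ in the $H^s(\Gamma)$-norm, $s<0$.

For a convolution operator $W$ such that $Wq$ belongs to $H^2_{\rm loc}(\R^3)$, we abbreviate
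\[
\cN[k,W]\varphi=
\begin{cases}
\nu\times\curl Wj-t\sigma(\ii kWj-\nabla W\rho)_T&\text{in the Maxwell case},\\
\partial_\nu W\varphi+t\sigma W\varphi&\text{in the Robin case}.
\end{cases}
\]

\begin{lemma}\label{lem:structure}
The operator $B_0:X\to Y$ is an isomorphism with $\|B_0^{-1}\|\lesssim1$. There holds
\begin{equation}\label{eq:structure}
B(k)=B_0+Q_0+kQ_1+k^2Q_2+\cN[k,G(k)-G(0)],
\end{equation}
where $Q_0,Q_1:X^{-1}\to Y$ and $Q_2:X^{-2}\to Y$ are bounded and independent of $k$. The family $B(k)$ is entire and Fredholm of index zero.
\end{lemma}

\begin{proof}
In the Robin case, take $Q_0=K_0'+t\sigma S_0$ and $Q_1=Q_2=0$. In the Maxwell case, take
\[
Q_0\varphi=M_0j_0,\qquad Q_1\varphi=\ii(\tfrac12+M_0)\mathsf L\rho-\ii t\sigma(S_0j_0)_T,\qquad Q_2\varphi=t\sigma(S_0\mathsf L\rho)_T .
\]
Since $S_0$ is elliptic and positive, $\nabla_\Gamma S_0$ maps $L^2_0$ isomorphically onto $\nabla_\Gamma H^1(\Gamma)$. Let $P$ be the orthogonal projection onto this space. Then $P\sigma$ is coercive on it. Hence $tP\sigma\nabla_\Gamma S_0\rho=P\psi$ determines $\rho$, and the other component of $B_0\varphi=\psi$ in (\ref{eq:hodge}) determines $j_0$.

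Finally, $-\Delta(G(k)-G(0))=k^2G(k)$. Thus $G(k)-G(0)$ maps $H^{-1}_{\rm comp}$ to $H^3_{\rm loc}$, and $B(k)-B_0$ is compact.
\end{proof}

Let $0<\omega_1\le\omega_2\le\cdots$ be the eigenfrequencies of the interior problem in $\cO$. The boundary condition is $E_T=0$ in the Maxwell case and $u=0$ in the Robin case. Weyl's law \cite{Wey12} states that
\begin{equation}\label{eq:weyl}
\#\{\ell:\omega_\ell\le r\}=c_0r^3+o(r^3),\qquad c_0=\frac{p\,|\cO|}{6\pi^2}.
\end{equation}

\begin{lemma}\label{lem:zeros}
\begin{enumerate}[(i)]
\item The solution operator continues meromorphically to $\C$ as $\cR(k)=U(k)B(k)^{-1}$.
\item We have $\mult(\cR,k_0)\le\mult(B^{-1},k_0)$, with equality if $k_0\notin\R$.
\item The dimension of $\ker B(\pm\omega_\ell)$ is at least the multiplicity of $\omega_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $U(k):X\to L^2(\Omega\cap B_R)$ is injective for $k\notin\R$. If the exterior field vanishes, then $E_T=0$, respectively $u|_\Gamma=0$. The interior problem has no non-real eigenfrequencies, so the interior field vanishes as well. The jump relations then give $\varphi=0$.

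\emph{Proof of (i):} For large $\lambda$, uniqueness for the exterior problem and injectivity of $U(\ii\lambda)$ show that $B(\ii\lambda)$ is injective, hence invertible. Now apply the analytic Fredholm theorem.

\emph{Proof of (ii):} The principal part of $UB^{-1}h$ depends linearly on that of $B^{-1}h$, which gives the inequality. For $k_0\notin\R$ this linear map is injective, because $U(k_0)$ does not annihilate the leading Laurent coefficient.

\emph{Proof of (iii):} Let $k=\pm\omega_\ell$ and extend an interior eigenfield by zero. The extension has compact support and solves the whole space equations with a source on $\Gamma$, namely $j=-\nu\times H^-$, respectively $\partial_\nu^-u$. It therefore equals $U(k)\varphi$, where $\varphi=\partial_\nu^-u$ in the Robin case. In the Maxwell case, $\rho=\dv_\Gamma j/(\ii k)$ and $j_0=j-\ii k\mathsf L\rho$. The exterior field is zero, so $B(k)\varphi=0$. The map from eigenfields to densities is injective.
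\end{proof}

\section{Stability analysis at imaginary wavenumbers}\label{sec:stab}

For $k=-\ii\lambda$, the kernel of $G(k)$ is $e^{\lambda|x|}/(4\pi|x|)$. We separate its growing part by means of
\begin{equation}\label{eq:Z}
Z(k)=G(k)-G(-k),\qquad\text{with kernel}\qquad
\frac{\ii\sin(k|x|)}{2\pi|x|}=\frac{\ii k}{8\pi^2}\int_{S^2}e^{\ii k\omega\cdot x}\,d\omega .
\end{equation}
This kernel is entire in $x\in\C^3$. We will approximate its potentials by polynomials and use the following inverse estimate.

\begin{lemma}\label{lem:markov}
Every polynomial $w$ of degree at most $m$, $m\ge1$, satisfies
\[
\|w\|_{C^1(\overline\cO)}\lesssim m^7\|w\|_{H^{-1}(\cO)} .
\]
\end{lemma}

\begin{proof}
Every point of $\overline\cO$ lies in a closed ball of fixed radius contained in $\overline\cO$. Markov's inequality on such balls \cite{Wil74} gives $\|\nabla w\|_\infty\lesssim m^2\|w\|_\infty$ on $\overline\cO$. Let $|w|$ be maximal at $x_0\in\overline\cO$. Then $|w-w(x_0)|\le|w(x_0)|/2$ on some ball in $\cO$ of radius $cm^{-2}$. Test $w$ with a nonnegative bump of height one on this ball. The bump has integral of order $m^{-6}$ and $H^1$-norm of order $m^{-1}$. Hence $\|w\|_\infty\lesssim m^5\|w\|_{H^{-1}(\cO)}$.
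\end{proof}

\begin{theorem}\label{thm:stab}
There is $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $t\in K\setminus\R$, the operators $B(\pm\ii\lambda;t)$ are invertible and
\[
\|B(\pm\ii\lambda;t)^{-1}\|\lesssim\frac{\lambda^{20}}{|\Im t|}.
\]
\end{theorem}

\begin{proof}
Let $k=\pm\ii\lambda$, so that $\ii k$ is real. Since the index is zero, it suffices to prove an a priori estimate. By density, we may assume that $\varphi\in X$ is smooth. Set
\[
\psi=B(k)\varphi,\qquad\delta=\|\psi\|/|\Im t| .
\]
Denote the exterior Cauchy data of $U(k)\varphi$ by $(f,g)$. Thus $(f,g)=(E_T,\nu\times H^+)$ in the Maxwell case and $(f,g)=(u|_\Gamma,\partial_\nu^+u)$ in the Robin case.

\textbf{Step 1.} (Control of the Cauchy data.) We claim that $(g,f)$ is real. The kernel of $S_k$ is real and symmetric. In the Robin case, $g=\partial_\nu^-u-\varphi$, so
\[
(g,f)=\int_\cO(|\nabla u|^2+\lambda^2|u|^2)-(\varphi,S_k\varphi)\in\R .
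\]
In the Maxwell case, $g=\nu\times H^-+j$. Green's formula and $\dv_\Gamma j=\ii k\rho$ give
\begin{equation}\label{eq:real}
(\nu\times H^-,f)=-\ii k\int_\cO(|E|^2+|H|^2),\qquad
(f,j)=\ii k\bigl[(S_kj,j)+(S_k\rho,\rho)\bigr].
\end{equation}
Both numbers are real, and the claim follows.

Now $\psi=g\mp t\sigma f$, with the upper sign in the Maxwell case. The imaginary part of $(\psi,f)$ gives $\sigma_0|\Im t|\,\|f\|^2\le\|\psi\|\,\|f\|$. Hence
\begin{equation}\label{eq:cauchy}
\|f\|+\|g\|\lesssim\delta .
\end{equation}

\textbf{Step 2.} (A weak bound for the growing part.) Replace $G(k)$ by the decaying kernel $G(\ii\lambda)$ in the definition of $U(k)\varphi$, and leave $k$ unchanged elsewhere. We mark the resulting quantities by a tilde. They solve the same differential equations, since $k^2=-\lambda^2$. Set $w=E-\tilde E$, respectively $w=u-\tilde u$. Then $w=0$ if $k=\ii\lambda$. If $k=-\ii\lambda$, then $w$ is formed with the kernel $Z(k)$.

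Let $\vartheta\in C_c^\infty(\cO)$ be a test function. In the Robin case, put $e=G(\ii\lambda)\vartheta$. Then
\[
\int_\cO u\vartheta=\int_\Gamma(e\,\partial_\nu^-u-f\partial_\nu e),\qquad\int_\cO\tilde u\vartheta=\int_\Gamma\varphi e ,
\]
and therefore
\[
\int_\cO w\vartheta=\int_\Gamma(eg-f\partial_\nu e).
\]
In the Maxwell case, $\vartheta$ is a vector field, and we put
\[
e=\Bigl(\ii k+\frac{\ii}{k}\nabla\dv\Bigr)G(\ii\lambda)\vartheta,\qquad h=\curl G(\ii\lambda)\vartheta .
\]
These fields satisfy $\curl e=\ii kh$ and $\curl h=-\ii ke+\vartheta$. Hence $\dv(E\times h-e\times H)=-E\cdot\vartheta$ in $\cO$, which gives
\[
\int_\cO E\cdot\vartheta=\int_\Gamma\bigl(f\cdot(\nu\times h)-e\cdot(\nu\times H^-)\bigr).
\]
The symmetry of $G(\ii\lambda)$ gives $\int_\cO\tilde E\cdot\vartheta=\int_\Gamma j\cdot e$. Subtracting, we obtain
\[
\int_\cO w\cdot\vartheta=\int_\Gamma\bigl(f\cdot(\nu\times h)-e\cdot g\bigr).
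\]
The operator $G(\ii\lambda):H^1(\R^3)\to H^3(\R^3)$ is bounded uniformly in $\lambda\ge1$. In both cases, the trace theorem and (\ref{eq:cauchy}) therefore yield
\begin{equation}\label{eq:weak}
\|w\|_{H^{-1}(\cO)}\lesssim\lambda\delta .
\end{equation}

\textbf{Step 3.} (A pointwise bound for the growing part.) By (\ref{eq:Z}), $w$ is entire and bounded by $e^{C\lambda}\|\varphi\|$ on the complex ball of radius $4R$. Let $w_m$ be its Taylor polynomial of degree $m=\lceil C_1\lambda\rceil$. If $C_1$ is sufficiently large, Cauchy's estimates give
\[
\|w-w_m\|_{C^1(\overline\cO)}\le e^{-\lambda}\|\varphi\| .
\]
We apply Lemma~\ref{lem:markov} to the components of $w_m$ and use (\ref{eq:weak}). This gives
\begin{equation}\label{eq:eta}
\|w\|_{C^1(\overline\cO)}\lesssim\eta:=\lambda^8\delta+\lambda^7e^{-\lambda}\|\varphi\| .
\end{equation}
In the Maxwell case, $H-\tilde H=\curl w/(\ii k)$. Hence, in both cases, (\ref{eq:cauchy}) and (\ref{eq:eta}) imply
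\begin{equation}\label{eq:tilde}
\|\tilde f\|+\|\tilde\psi\|\lesssim\eta .
\end{equation}

\textbf{Step 4.} (Recovery of the density.) In the Robin case, $(\tilde f,\varphi)=(S_{\ii\lambda}\varphi,\varphi)$. In the Maxwell case, the second identity in (\ref{eq:real}) holds for $\tilde f$, with $S_{\ii\lambda}$ in place of $S_k$. Moreover,
\[
\|j\|\lesssim\lambda\|\varphi\|,\qquad\|j_0\|_{-1/2}\lesssim\|j\|_{-1/2}+\lambda\|\rho\|_{-1/2}.
\]
Thus (\ref{eq:coercive}) and (\ref{eq:tilde}) give, in both cases,
\begin{equation}\label{eq:weakphi}
\|\varphi\|_{X^{-1/2}}^2\lesssim\lambda^4\eta\|\varphi\| .
\end{equation}
As in (\ref{eq:structure}), we have
\[
\tilde\psi=\bigl(B_0+Q_0+kQ_1+k^2Q_2+\cN[k,G(\ii\lambda)-G(0)]\bigr)\varphi .
\]
By elliptic regularity, $G(\ii\lambda)-G(0)$ maps $H^{-1}_{\rm comp}$ to $H^3_{\rm loc}$ with bounds $O(\lambda^2)$. So all terms other than $B_0$ have norm $O(\lambda^4)$ from $X^{-1/2}$ to $Y$. We invert $B_0$ and insert (\ref{eq:tilde}) and (\ref{eq:weakphi}) to get
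\[
\|\varphi\|\lesssim\eta+\lambda^6(\eta\|\varphi\|)^{1/2}.
\]
Consequently,
\[
\|\varphi\|\lesssim\lambda^{12}\eta=\lambda^{20}\delta+\lambda^{19}e^{-\lambda}\|\varphi\| .
\]
For large $\lambda$, the last term is absorbed.
\end{proof}

\section{Frequency splittings}\label{sec:split}

\subsection{Singular values and determinants}

For a compact operator $T$ with singular values $s_\ell(T)$, set
\[
\mathfrak d(T)=\sum_\ell\ln(1+s_\ell(T)),\qquad\mathfrak r(T)=\sum_\ell\min\{1,s_\ell(T)\}.
\]
Clearly $\mathfrak r\le\mathfrak d/\ln2$. Composition with a bounded operator $A$ increases each quantity by at most the factor $\max\{1,\|A\|\}$. Both are subadditive, by Rotfel'd's inequality \cite{Rot67}: the functional $\sum_\ell F(s_\ell(T))$ is subadditive whenever $F$ is concave and nondecreasing with $F(0)=0$.

\begin{lemma}\label{lem:det}
For $T$ of trace class, $\ln|\det(I+T)|\le\mathfrak d(T)$. If $I+T$ is invertible, then
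\[
\ln|\det(I+T)|\ge-C\,\mathfrak r(T)\ln\bigl(2+\|(I+T)^{-1}\|\bigr)
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The first assertion is Weyl's inequality. For the second, split the singular value decomposition as $T=T_1+T_0$, where $T_1$ contains the singular values larger than $1/2$. Then $T_1$ has rank at most $2\mathfrak r(T)$. The operator $T_0$ has norm at most $1/2$ and trace norm at most $\mathfrak r(T)$, so $|\det(I+T_0)|\ge e^{-2\mathfrak r(T)}$.

The operator $(I+T_0)^{-1}(I+T)$ has at most $2\mathfrak r(T)$ eigenvalues different from $1$, counted with multiplicity. Each has modulus at least $\frac23\|(I+T)^{-1}\|^{-1}$. The assertion follows by multiplying the two determinants.
\end{proof}

\subsection{The splitting of the fundamental solution}

Let $\Lambda\ge2$ and $|k|\le\Lambda$. Set $\mu=\gamma\Lambda$, where $\gamma\ge4$ will be fixed in Lemma~\ref{lem:high}. Let $G^{\rm hi}(k)$ be the Fourier multiplier with symbol $1_{|\xi|>\mu}(|\xi|^2-k^2)^{-1}$. It is holomorphic for $|k|<\mu$.

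For $\Im k>0$, polar coordinates show that $G(k)-G^{\rm hi}(k)$ has the kernel
\begin{equation}\label{eq:low}
\frac1{4\pi^2}\int_{-\mu}^{\mu}\frac{\sin(s|x|)}{|x|}\,\frac{ds}{s-k}.
\end{equation}
Let $\mathcal C^\pm$ be the polygonal path through $-\mu$, $-\mu\pm\ii$, $\mu\pm\ii$, $\mu$. Define $G^{\rm lo}(k)$ by the integral (\ref{eq:low}) over $\mathcal C^-$ if $\Im k\ge0$, and over $\mathcal C^+$ if $\Im k<0$. In either case the path has distance at least $1$ from $k$. Analytic continuation and the residue theorem give
\begin{equation}\label{eq:split}
G(k)-G(0)=W^{\rm hi}(k)+W^{\rm lo}(k)+1_{\Im k<0}\,Z(k),
\end{equation}
where $W^{\rm hi}(k)=G^{\rm hi}(k)-G^{\rm hi}(0)$ and $W^{\rm lo}(k)=G^{\rm lo}(k)-G^{\rm lo}(0)$. The sum of the last two terms in (\ref{eq:split}) has a smooth kernel that is holomorphic in $k$.

We also split frequencies on $\Gamma$. Let $\Pi$ be the orthogonal projection in $X$ onto the eigenspaces of the Laplacian with eigenvalues at most $\mu^2$. On tangential fields we use the Hodge Laplacian, which preserves $L^2_{T,0}$. Then
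\begin{equation}\label{eq:Pi}
\operatorname{rank}\Pi\lesssim\mu^2,\qquad\|(I-\Pi)\varphi\|_{X^{-s}}\lesssim\mu^{-s}\|\varphi\|\quad(s=1,2).
\end{equation}

\subsection{Estimates for the frequency splittings}

Set
\[
T^{\rm hi}(k)=Q_0+kQ_1+k^2Q_2+\cN[k,W^{\rm hi}(k)],\qquad A(k)=B_0+T^{\rm hi}(k)(I-\Pi).
\]

\begin{lemma}\label{lem:high}
There is $\gamma\ge4$, independent of $\Lambda$ and of $t\in K$, such that for $|k|\le\Lambda$
\[
\|A(k)\|+\|A(k)^{-1}\|\lesssim1,\qquad\mathfrak d(T^{\rm hi}(k)\Pi)\lesssim\Lambda^2\ln\Lambda .
\]
\end{lemma}

\begin{proof}
If $v$ has Fourier support in $|\xi|\le2s$ with $s\ge1$, the multiplicative trace inequality gives $\|v|_\Gamma\|\lesssim s^{1/2}\|v\|_{L^2(\R^3)}$. The symbol of $W^{\rm hi}(k)$ is supported in $|\xi|>\mu$ and bounded by $2\Lambda^2|\xi|^{-4}$. We apply the trace estimate and its dual on each dyadic shell and sum. This yields
\[
\|(\partial^\alpha W^{\rm hi}(k)q)|_\Gamma\|\lesssim\Lambda^2\mu^{|\alpha|-3}\|q\|,\qquad|\alpha|\le1 ,
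\]
with a constant independent of $\gamma$.

In the Maxwell case, (\ref{eq:Pi}) shows that $\|j\|\lesssim\|\varphi\|$ for $\varphi$ in the range of $I-\Pi$. Together with Lemma~\ref{lem:structure}, we obtain in both cases
\[
\|T^{\rm hi}(k)(I-\Pi)\|\lesssim\frac\Lambda\mu+\frac{\Lambda^2}{\mu^2}+\frac{\Lambda^3}{\mu^3}\lesssim\frac1\gamma .
\]
For large $\gamma$, a Neumann series therefore inverts $A(k)$. With $\gamma$ fixed, $T^{\rm hi}(k)\Pi$ has rank $O(\Lambda^2)$ and norm $O(\Lambda^2)$, which gives the last estimate.
\end{proof}

From now on, $\gamma$ is fixed as in Lemma~\ref{lem:high}.

\begin{lemma}\label{lem:low}
For $|k|\le\Lambda$ we have
\[
\mathfrak d(\cN[k,W^{\rm lo}(k)])\lesssim\Lambda^{5/2},\qquad
\mathfrak d(\cN[k,Z(k)])\lesssim|k|^3+\ln^3\Lambda,\qquad
\mathfrak r(\cN[k,Z(k)])\lesssim\Lambda^2 .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Write $\sin(s|x|)/|x|$ as an integral of plane waves, as in (\ref{eq:Z}). On bounded sets, the derivatives of order $\ell$ of the kernel of $W^{\rm lo}(k)$ are then $O(\Lambda^{\ell+2})$. Up to the bounded factor $t\sigma$, each term of $\cN[k,W^{\rm lo}(k)]$ therefore maps $X$ to $H^{16}(\Gamma)$ with norm $O(\Lambda^{20})$. The embedding $H^{16}(\Gamma)\subset L^2(\Gamma)$ has singular values $O(\ell^{-8})$. So each term satisfies $s_\ell\lesssim(\Lambda^{5/2}/\ell)^8$, and the first estimate follows.

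\textbf{Step 2.} By (\ref{eq:Z}), the kernel of $Z(k)$ is an integral of $e^{\ii k\omega\cdot x}e^{-\ii k\omega\cdot y}$ over $\omega\in S^2$. Replace the second factor by its Taylor polynomial of degree less than $m$. As a function of $\omega$, this polynomial lies in a fixed space of dimension $m^2$. We thus obtain an approximation to $\cN[k,Z(k)]$ of rank at most $4m^2$, with error at most
\[
C\Lambda^3e^{2R|k|}\frac{(R|k|)^m}{m!}.
\]
This is at most $2^{-m}$ for $m\ge m_0:=\lceil C_2(|k|+\ln\Lambda)\rceil$, if $C_2$ is large. Hence $s_{4m^2+1}\le2^{-m}$ for $m\ge m_0$, and $s_1\le e^{Cm_0}$. It follows that $\mathfrak d\lesssim m_0^3$ and $\mathfrak r\lesssim m_0^2$.
\end{proof}

\begin{proposition}\label{prop:det}
For every $\Lambda\ge2$ there is a function $D_\Lambda(k;t)$, holomorphic in a neighborhood of $\{|k|\le\Lambda\}\times K$, with the following properties.
\begin{enumerate}[(i)]
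\item It vanishes exactly where $B(k;t)$ is not invertible. The order of a zero $k_0$ of $D_\Lambda(\cdot\,;t)$ is $\mult(B^{-1},k_0)$.
\item $\ln|D_\Lambda(k;t)|\le C\Lambda^{5/2}+C|k|^3\,1_{\Im k<0}$.
\item If $B(k;t)$ is invertible, then
\[
\ln|D_\Lambda(k;t)|\ge-C\Lambda^{5/2}\ln\bigl(2+\|B(k;t)^{-1}\|\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By (\ref{eq:structure}) and (\ref{eq:split}), we have $B=A(I+T)$ with
\[
T=A^{-1}\bigl(T^{\rm hi}\Pi+\cN[k,W^{\rm lo}+1_{\Im k<0}Z]\bigr).
\]
This operator is of trace class and holomorphic in $(k,t)$. Set $D_\Lambda=\det(I+T)$. Then (i) follows from (\ref{eq:GS}). Lemmas~\ref{lem:high} and~\ref{lem:low} give
\[
\mathfrak d(T)\lesssim\Lambda^{5/2}+|k|^3\,1_{\Im k<0},\qquad\mathfrak r(T)\lesssim\Lambda^{5/2}.
\]
Since $(I+T)^{-1}=B^{-1}A$, assertions (ii) and (iii) follow from Lemma~\ref{lem:det}.
\end{proof}

\section{Stability for real boundary parameters}\label{sec:real}

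For real $t$, there can be purely imaginary resonances, so we cannot expect a bound at every imaginary wavenumber. A bound at the integers will be enough.

\begin{definition}
A parameter $t\in\cT$ is called stable if there are $\theta$ and $n_0$ such that the operators $B(\pm\ii n;t)$ are invertible and
\begin{equation}\label{eq:stable}
\|B(\pm\ii n;t)^{-1}\|\le n^\theta\qquad\text{for all integers }n\ge n_0 .
\end{equation}
We denote by $\mathcal E$ the set of parameters in $\cT$ that are not stable.
\end{definition}

\begin{theorem}\label{thm:real}
The set $\mathcal E$ is contained in $\R$ and has Hausdorff dimension zero.
\end{theorem}

\begin{proof}
Non-real parameters are stable by Theorem~\ref{thm:stab}. The set $\cT\cap\R$ is a countable union of intervals $J=[t_0-a,t_0+a]$ such that the disc $K=\{|t-t_0|\le4a\}$ lies in $\cT$. It suffices to consider one such interval.

\textbf{Step 1.} (Number of singular parameters.) Put $t_1=t_0+\ii a$, and let $n$ be large. By Proposition~\ref{prop:det} and Theorem~\ref{thm:stab}, we have
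\[
\sup_{t\in K}\ln|D_n(\pm\ii n;t)|\lesssim n^3,\qquad\ln|D_n(\pm\ii n;t_1)|\ge-Cn^{5/2}\ln n .
\]
Let $\mathcal Z_n$ be the set of $t$ with $|t-t_1|\le2a$ for which $B(\ii n;t)$ or $B(-\ii n;t)$ is not invertible. Jensen's formula on the disc $|t-t_1|\le3a$ gives $\#\mathcal Z_n\lesssim n^3$.

\textbf{Step 2.} (A bound away from $\mathcal Z_n$.) Let $t\in J$, $0<\varepsilon\le a/2$ and $\operatorname{dist}(t,\mathcal Z_n)>\varepsilon$. Then
\[
\tau\mapsto\bigl((\tau-t)^2-\varepsilon^2\bigr)B(\pm\ii n;\tau)^{-1}
\]
is holomorphic on the closed disc $|\tau-t|\le\varepsilon$. On the boundary circle, the scalar factor has modulus $2\varepsilon|\Im\tau|$. By Theorem~\ref{thm:stab}, the function is $O(\varepsilon n^{20})$ there. The maximum principle, evaluated at $\tau=t$, gives
\[
\|B(\pm\ii n;t)^{-1}\|\lesssim n^{20}/\varepsilon .
\]

\textbf{Step 3.} (Covering.) Let $t\in\mathcal E\cap J$ and let $L\ge1$ be arbitrary. By Step~2 with $\varepsilon=n^{-L}$, we must have $\operatorname{dist}(t,\mathcal Z_n)\le n^{-L}$ for infinitely many $n$. For $s>4/L$, the series $\sum_nn^3n^{-Ls}$ converges. Hence $\mathcal E\cap J$ has vanishing $s$-dimensional Hausdorff measure. Let $L\to\infty$.
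\end{proof}

\section{Counting the resonances}\label{sec:count}

\subsection{A Carleman-type inequality}

The next lemma is a form of Carleman's formula in the two half-planes $\pm\Re z>0$. It shows that zeros on the real axis must be balanced by zeros in $\Sigma$. We write $z=x+\ii y$.

\begin{lemma}\label{lem:carleman}
Let $v$ be subharmonic in the unit disc, with Riesz measure $\mathfrak m=\Delta v/(2\pi)$. Assume that
\begin{enumerate}[(a)]
\item $v(z)\le C_0|z|^3$ everywhere, and $v=0$ for $y>0$;
\item $v(\ii y)\ge0$ for $-1<y<0$;
\item $\mathfrak m$ is at least the measure $3c_0x^2\,dx$ on the segment $(-1,1)$.
\end{enumerate}
For $0<\varepsilon<1/16$, let $0\le\chi\le1$ be smooth, supported in $(\varepsilon,1/4)$, equal to $1$ on $[2\varepsilon,1/8]$, and such that $s|\chi'(s)|+s^2|\chi''(s)|$ is bounded by an absolute constant. Set
\[
\Phi(z)=\chi(|z|)\,\frac{|x|(x^2-3y^2)}{|z|^6},\qquad\Psi=1_{y<0}\max\{-\Phi,0\}.
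\]
Then
\[
\int\Psi\,d\mathfrak m\ge6c_0\ln(1/\varepsilon)-C_*,
\]
where $C_*$ depends only on $C_0$ and $c_0$.
\end{lemma}

\begin{proof}
Let $0<s\le1/8$. Since $v(\ii s)=0$, the mean of $v$ over the disc with center $\ii s$ and radius $3s$ is nonnegative. This disc contains $\{|z|<2s\}$, so (a) gives
\begin{equation}\label{eq:L1}
\int_{|z|<2s}|v|\le CC_0s^5 .
\end{equation}

We have $\Phi=\chi(|z|)\operatorname{sgn}(x)\Re z^{-3}$, and $\Re z^{-3}$ is harmonic for $z\neq0$ and vanishes for $x=0$. In the sense of distributions, therefore,
\[
\Delta\Phi=-6\chi(|y|)\,y^{-4}\,\delta_0(x)+F .
\]
Here $|F|\le C|z|^{-5}$, and $F$ is supported in the annuli $\varepsilon\le|z|\le2\varepsilon$ and $1/8\le|z|\le1/4$.

Let $v_\kappa\ge v$ be radial mollifications of $v$. By (a) and (b), they are nonnegative on the imaginary axis away from $0$. Hence
\[
\int\Phi\,\Delta v_\kappa=\langle\Delta\Phi,v_\kappa\rangle\le\int Fv_\kappa .
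\]
Let $\kappa\to0$ and apply (\ref{eq:L1}) with $s=\varepsilon$ and $s=1/8$. We obtain $\int\Phi\,d\mathfrak m\le CC_0$.

The measure $\mathfrak m$ vanishes for $y>0$, and $\Phi\ge0$ on the real axis. So the negative part of $\Phi$ has the same integral as $\Psi$. By (c),
\[
\int\Psi\,d\mathfrak m\ge2\int_{2\varepsilon}^{1/8}x^{-3}\cdot3c_0x^2\,dx-CC_0 ,
\]
which is the assertion.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $\cO\subset\R^3$ be a nonempty bounded open set with smooth boundary and connected exterior. Let $\sigma\in L^\infty(\Gamma)$ with $\sigma\ge\sigma_0>0$. Consider either the Maxwell problem (\ref{eq:M}), with $\cT=\C\setminus(-\infty,0]$ and $p=2$, or the Robin problem (\ref{eq:R}), with $\cT=\C$ and $p=1$.

There is a set $\mathcal E\subset\R$ of Hausdorff dimension zero such that the following holds for every $t\in\cT\setminus\mathcal E$.
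\begin{enumerate}[(i)]
\item There are $c,C,r_0>0$ with
\[
cr^3\le N_\Sigma(r)\le N(r)\le Cr^3\qquad\text{for all }r\ge r_0 .
\]
\item There holds
\[
\limsup_{r\to\infty}\frac{N_\Sigma(r)}{r^3}\ \ge\ \liminf_{r\to\infty}\frac1{\ln r}\int_1^r\frac{N_\Sigma(s)}{s^4}\,ds\ \ge\ \frac{p\,|\cO|}{3\pi^2}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal E$ be the set of Theorem~\ref{thm:real}, and fix a stable $t$. Constants may now depend on $t$. By (\ref{eq:stable}) and Proposition~\ref{prop:det}(iii),
\begin{equation}\label{eq:lower}
\ln|D_\Lambda(\pm\ii n)|\ge-C\Lambda^{5/2}\ln\Lambda\qquad\text{for all integers }n_0\le n\le\Lambda .
\end{equation}

\textbf{Step 1.} (Upper bound.) For large $r$, take $\Lambda=8r$ and an integer $n\in[r,2r]$. Apply Jensen's formula on the disc with center $\ii n$ and radius $6r$. By (\ref{eq:lower}) and Proposition~\ref{prop:det}(ii), the function $D_\Lambda$ has $O(r^3)$ zeros in $|k-\ii n|\le3r$. This disc contains $\{|k|\le r\}$, so Lemma~\ref{lem:zeros}(ii) gives $N(r)\le Cr^3$.

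\textbf{Step 2.} (Passage to the limit.) The functions
\[
v_\Lambda(z)=\Lambda^{-3}\ln|D_\Lambda(\Lambda z)|,\qquad|z|<1,
\]
are subharmonic and uniformly bounded above. By (\ref{eq:lower}), no subsequence tends to $-\infty$ locally uniformly. We use the compactness theorem for subharmonic functions \cite[Thm.~4.1.9]{Hor90}. It states that every sequence $\Lambda\to\infty$ then has a subsequence along which $v_\Lambda$ converges in $L^1_{\rm loc}$ to a subharmonic function $v$, and that
\[
\limsup v_\Lambda(z_\Lambda)\le v(z)\qquad\text{whenever }z_\Lambda\to z .
\]
Along this subsequence, the Riesz measures
\[
\mathfrak m_\Lambda=\Lambda^{-3}\sum_{D_\Lambda(k)=0}\delta_{k/\Lambda}
\]
converge weakly to the Riesz measure $\mathfrak m$ of $v$.

We check the hypotheses of Lemma~\ref{lem:carleman}. Choosing $z_\Lambda=\pm\ii\lfloor y\Lambda\rfloor/\Lambda$ and using (\ref{eq:lower}), we get $v(\pm\ii y)\ge0$ for $0<y<1$. This gives (b). Proposition~\ref{prop:det}(ii) shows that $v\le C_0|z|^3$, with $C_0$ independent of the subsequence, and that $v\le0$ in the upper half-disc. Since $v(\ii/2)\ge0$, the maximum principle gives $v=0$ there. This proves (a). Finally, (c) follows from Lemma~\ref{lem:zeros}(iii), (\ref{eq:GS}) and Weyl's law (\ref{eq:weyl}).

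\textbf{Step 3.} (Resonances in an annulus.) The function $\Psi$ of Lemma~\ref{lem:carleman} is continuous and has compact support in the unit disc. It vanishes outside $\Sigma\cap\{\varepsilon<|z|<1/4\}$ and satisfies $\Psi\le|z|^{-3}$. By Lemma~\ref{lem:zeros}(ii), the zeros of $D_\Lambda$ in $\Sigma$ are the resonances, with the same multiplicities. Denote the resonances in $\Sigma$ by $k_\ell$. Then
\[
\sum_{\varepsilon\Lambda<|k_\ell|\le\Lambda}|k_\ell|^{-3}\ge\int\Psi\,d\mathfrak m_\Lambda .
\]
Since the sequence $\Lambda\to\infty$ in Step~2 was arbitrary, Lemma~\ref{lem:carleman} yields
\begin{equation}\label{eq:annulus}
\liminf_{\Lambda\to\infty}\sum_{\varepsilon\Lambda<|k_\ell|\le\Lambda}|k_\ell|^{-3}\ge6c_0\ln(1/\varepsilon)-C_*
\end{equation}
for every $0<\varepsilon<1/16$, with $C_*$ independent of $\varepsilon$.

\textbf{Step 4.} (Conclusion.) Fix $\varepsilon$ so that the right-hand side of (\ref{eq:annulus}) exceeds $1$. Each term of the sum is at most $(\varepsilon\Lambda)^{-3}$. Hence $N_\Sigma(\Lambda)\ge\varepsilon^3\Lambda^3$ for all large $\Lambda$, which proves (i).

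Next, add the estimates (\ref{eq:annulus}) over the annuli with $\Lambda=r,\varepsilon r,\varepsilon^2r,\dots$, as long as $\Lambda$ is large. This gives
\[
\liminf_{r\to\infty}\frac1{\ln r}\sum_{|k_\ell|\le r}|k_\ell|^{-3}\ge6c_0-\frac{C_*}{\ln(1/\varepsilon)} .
\]
We let $\varepsilon\to0$. By partial summation and Step~1,
\[
\sum_{|k_\ell|\le r}|k_\ell|^{-3}=3\int_1^r\frac{N_\Sigma(s)}{s^4}\,ds+O(1).
\]
Since $2c_0=p|\cO|/(3\pi^2)$, this proves the second inequality in (ii). The first is elementary.
\end{proof}

\begin{remark}
The proof applies to every parameter that satisfies (\ref{eq:stable}). To treat a prescribed real $t$, such as the Neumann condition $t=0$ in (\ref{eq:R}), it would suffice to verify (\ref{eq:stable}) for that value. We do not know whether $\mathcal E$ is empty.
\end{remark}

\end{document}
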